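# Sharp relaxation times for the one-spin facilitated Fredrickson–Andersen model at low temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-spin facilitated Fredrickson–Andersen model on $\mathbb Z^d$, in which a site can change its state only when it has a neighbouring particle. As the particle density $q$ tends to zero, we determine the spectral gap up to a factor $1+o(1)$ in every dimension. It is asymptotic to $q^3/4$ for $d=1$, to $2\pi q^2/\log(1/q)$ for $d=2$, and to $K_dq^2$ for $d\ge3$, where $K_d$ is the capacity of an explicit electrical network. For $d=2$ even the order of magnitude was open, and the result proves a conjecture of Shapira and of Hartarsky and Toninelli. For $d\ge2$ we also show that the persistence time of the origin is asymptotically exponential, and we identify its mean. The proofs for $d\ge2$ treat the splitting of one particle into two as a *homogeneous nucleation* event, whose rate is the capacity of a single random walk.

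## 1 Introduction and main results

### 1.1 Background

Kinetically constrained models were introduced by Fredrickson and Andersen [6] to describe slow relaxation in glass-forming liquids. The simplest isotropic example is the one-spin facilitated model (FA-1f). Its only parameter is the density $q$ of facilitating sites, and low temperature corresponds to $q\downarrow0$. The basic question is how fast the spectral gap vanishes in this limit.

Cancrini, Martinelli, Roberto and Toninelli [3, Theorem 6.4] proved that the gap is of order $q^3$ for $d=1$. Up to constants, they placed it between $q^2/\log(1/q)$ and $q^2$ for $d=2$, and between $q^2$ and $q^{1+2/d}$ for $d\ge3$. Shapira [12] showed that the order is $q^2$ for $d\ge3$, in agreement with the reaction-diffusion picture of Jack, Mayer and Sollich [9]. He also found the order of the mean persistence time. On a two-dimensional torus carrying $O(1)$ particles the gap has order $q^2/\log(1/q)$, by [12] and Hartarsky, Martinelli and Toninelli [7]. Shapira predicted the same order on $\mathbb Z^2$ and left this open. It appears as Conjecture 4.3 in the monograph of Hartarsky and Toninelli [8]. To our knowledge, the leading constant was not known rigorously in any dimension.

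We prove the conjecture and find the leading constant in all dimensions. The main idea comes from the work of Bovier, den Hollander and Spitoni [1] on nucleation in the Kawasaki lattice gas. They show that a capacity of a large dilute system factorizes into a volume, a Gibbs weight and the capacity of *one random walk*. For the lower bound they insert a droplet into an empty window and freeze all other particles. They then carry one particle away from the droplet along a harmonic flow that *leaks* in an annulus. In our setting the droplet is a single particle, and the event being nucleated is the separation of a second particle from it.

The gap in infinite volume is not a capacity, so further arguments are needed. We show that the bisection method of [3] loses only a factor $1+O(M^{-1/2})$ when it is stopped at boxes carrying about $M$ particles. In such a box we condition on the number of particles, as in [7], and compute the rates of the resulting birth-death chain with the method of [1]. The upper bound uses the cluster count of [12], corrected by the equilibrium potential of a pair of particles. For $d=1$ diffusion and splitting take place on the same time scale, and we give a separate martingale argument.

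### 1.2 The spectral gap

A configuration is a set $A\subset\mathbb Z^d$. We call its elements *particles*; they are also known as vacancies or infections. Put $\eta_x=1_{\{x\in A\}}$ and $p=1-q$, and let $\mu$ be the product measure with $\mu(\eta_x)=q$. Write $x\sim y$ for nearest neighbours, and let $c_x(A)$ be the indicator that $x$ has a neighbour in $A$. A particle is created at an empty site $x$ at rate $qc_x$, and removed from an occupied site $x$ at rate $pc_x$.

This process $(A_t)_{t\ge0}$ is reversible with respect to $\mu$. With $\nabla_xf(A)=f(A\cup\{x\})-f(A\setminus\{x\})$, its Dirichlet form and spectral gap are
$$
\mathcal D(f)=pq\sum_x\mu\big(c_x(\nabla_xf)^2\big)=q\sum_x\mu\big((1-\eta_x)c_x(\nabla_xf)^2\big),
\qquad
\mathrm{gap}=\inf_f\frac{\mathcal D(f)}{\mathrm{Var}(f)}, \tag{1.1}
$$
where the infimum runs over non-constant local functions.

**Definition 1.1.** For an edge $e=\{z,z'\}$ of $\mathbb Z^d$, put $\|e\|=\min(|z|_1,|z'|_1)$ and $(\nabla_eh)^2=[h(z)-h(z')]^2$.

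(a) The *resistance* $R(e)$ equals $0$ if $\|e\|=0$, equals $3$ if $\|e\|=1$, and equals $2$ if $\|e\|\ge2$.

(b) $\mathcal E_R(h)=\sum_{e:R(e)>0}(\nabla_eh)^2/R(e)$.

(c) For $d\ge3$, $K_d$ is the infimum of $\mathcal E_R(h)$ over finitely supported $h\colon\mathbb Z^d\to\mathbb R$ with $h=1$ on $\{|z|_1\le1\}$.

**Theorem 1.2.** *As $q\downarrow0$:*

(a) *For $d=2$,*
$$\mathrm{gap}=[1+o(1)]\,\frac{2\pi q^2}{\log(1/q)}.$$

(b) *For $d\ge3$,*
$$\mathrm{gap}=[1+o(1)]\,K_d\,q^2.$$

(c) *For $d=1$,*
$$\mathrm{gap}=[1+O(\sqrt q)]\,\frac{q^3}{4}.$$

We write $\kappa=2\pi q^2/\log(1/q)$ for $d=2$ and $\kappa=K_dq^2$ for $d\ge3$. This is the rate at which a particle splits into two well-separated particles. The network describes their relative position. A hop consists of a creation followed by a removal, which gives resistance $2$. Adjacent particles merge almost at once, which gives resistance $0$. The value $3$ arises because, in a chain of three particles, two different hops share the removal of the middle one.

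**Remarks:**
(1) For $d\ge3$, let $G_d$ be the expected number of visits to the origin of simple random walk started there. With unit resistances, $\{|z|_1\le1\}$ has capacity $2d/(G_d-1)$. Hence $K_d$ lies between $\frac13$ and $\frac12$ times this number.

(2) For $q=e^{-\beta}$ and $d=2$, the relaxation time is $[1+o(1)]\beta e^{2\beta}/2\pi$. The factor $\beta$ has the same origin as the one in the Kawasaki nucleation time in [1].

(3) The constant in (c) can be guessed by inserting the effective hopping rate $q/2$ into the solvable coagulation model of Burschka, Doering and ben-Avraham [2]. Our proof does not use that model.

### 1.3 The persistence time

Let $\tau=\inf\{t\ge0\colon0\in A_t\}$. Put
$$
\kappa'=\frac{2\pi q^2}{\log(1/q)}\quad(d=2),\qquad\kappa'=\frac{2d\,q^2}{2G_d-1}\quad(d\ge3).
$$

**Theorem 1.3.** *Let $d\ge2$ and start the process from $\mu$. As $q\downarrow0$,*
$$
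\kappa'\,\mathbb E_\mu(\tau)\to1,\qquad\mathbb P_\mu(\kappa'\tau>t)\to e^{-t}\quad\forall\,t\ge0.
$$

In particular, in the plane the mean persistence time and the relaxation time are asymptotically equal.

### 1.4 Outline

Section 2 collects variational formulas and constructs the flow. Section 3 proves Theorem 1.2(a–b), Section 4 proves Theorem 1.2(c), and Section 5 proves Theorem 1.3. Appendices A and B contain the bisection argument and the estimate for the birth-death chain.

Constants $C$ do not depend on $q$, but may depend on parameters that are held fixed as $q\downarrow0$. Constants $C_d$ depend only on $d$.

## 2 Basic ingredients

### 2.1 Variational formulas

**Lemma 2.1.** *Let $\Phi=\sum_xw_x$ be the formal sum of the translates of a local function $w$, so that $\nabla_0\Phi$ is a well-defined local function. If $\mu(\nabla_0\Phi)\ne0$, then*
$$
\mathrm{gap}\le\frac{\mu(c_0(\nabla_0\Phi)^2)}{\mu(\nabla_0\Phi)^2}.
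$$

*Proof.* Take $f=\sum_{x\in\Lambda}w_x$ and let the cube $\Lambda$ increase to $\mathbb Z^d$ at fixed $q$. The function $\nabla_yf$ is a translate of $\nabla_0\Phi$ for $y\in\Lambda$ and is zero for $y\notin\Lambda$, except at $o(|\Lambda|)$ sites, where it is bounded. Hence $\mathcal D(f)/|\Lambda|\to pq\,\mu(c_0(\nabla_0\Phi)^2)$. Since $\mathrm{Cov}(f,\eta_y)=pq\,\mu(\nabla_yf)$, Bessel's inequality gives $\mathrm{Var}(f)\ge pq\sum_y\mu(\nabla_yf)^2$. ∎

Let $\mathcal V_0$ be the set of non-zero local functions that vanish on $\{0\in A\}$. For $s\ge0$,
$$
\int_0^\infty e^{-st}\,\mathbb P_\mu(\tau>t)\,dt=\sup_{g\in\mathcal V_0}\frac{\mu(g)^2}{\mathcal D(g)+s\mu(g^2)}. \tag{2.1}
$$
For $s>0$ this is the standard variational formula for $\langle1,(s-\mathcal L_0)^{-1}1\rangle$, where $\mathcal L_0$ generates the process killed at time $\tau$. Its form is the restriction of $\mathcal D$ to functions vanishing on $\{0\in A\}$, and local functions are a core. The case $s=0$, used in [12], follows by monotone convergence.

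### 2.2 Equilibration at fixed particle number

For a box $\Lambda$, put $N_\Lambda=|A\cap\Lambda|$ and
$$
\mathcal D_\Lambda(f)=pq\sum_{x\in\Lambda}\mu\big(c_x(A\cap\Lambda)(\nabla_xf)^2\big).
$$
Let $A^{xy}$ be $A$ with the states of $x$ and $y$ exchanged.

**Lemma 2.2.** *If $\Lambda$ has sides at most $\ell$, then for every local $f$,*
$$
\sum_{\{x,y\}\subset\Lambda,\ x\sim y}\mu\big([f(A^{xy})-f(A)]^2\big)\le\frac{8d}{q}\,\mathcal D_\Lambda(f), \tag{2.2}
$$
$$
\mu\big(\mathrm{Var}(f\mid N_\Lambda,A\setminus\Lambda)\big)\le\frac{C_d\,\ell^2}{q}\,\mathcal D_\Lambda(f). \tag{2.3}
$$

*Proof.* Let $f^{ij}$ be $f$ with $(\eta_x,\eta_y)$ set to $(i,j)$. Comparing $f^{10}$ and $f^{01}$ with $f^{11}$, we bound the summand in (2.2) by
$$
2pq\,\mu([f^{10}-f^{01}]^2)\le4p\,\big[\mu(\eta_x(\nabla_yf)^2)+\mu(\eta_y(\nabla_xf)^2)\big].
$$
Summation gives (2.2). On a finite connected graph, the exclusion process with any non-trivial number of particles has the same gap as the random walk [4]. On $\Lambda$ this gap is at least $1/(C_d\ell^2)$, which gives (2.3). ∎

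For $d\ge2$ and $\ell=O(q^{-1/d})$ we have
$$
\ell^2/q=o(1/\kappa). \tag{2.4}
$$
This separation of time scales fails for $d=1$.

### 2.3 Three particles

Call a three-point set $T$ *mobile* if it contains two adjacent sites. A *representation* of $T$ is a pair $(x,e)$, with $e=\{z,z'\}$ an edge not containing $0$, such that $T=\{x,x+z,x+z'\}$.

**Lemma 2.3.** *For every mobile $T$ and all real $(t_y)_{y\in T}$,*
$$
\sum_{(x,e)\text{ representing }T}\frac{(t_{x+z}-t_{x+z'})^2}{R(e)}\le\sum_{y\in T}c_y(T)\,t_y^2. \tag{2.5}
$$
*Equality holds if $\sum_{y\in T}c_y(T)t_y=0$ and, when $T$ is connected, $t$ takes the same value at its two ends.*

*Proof.* If $T$ has one adjacent pair, then it has one representation, with $R(e)=2$. In this case (2.5) reads $\frac12(a-b)^2\le a^2+b^2$, with equality for $b=-a$.

Otherwise $T$ is a path of three sites. It has two representations, both with $R(e)=3$, and (2.5) reads $\frac13[(a-b)^2+(c-b)^2]\le a^2+b^2+c^2$. This holds because the largest Laplacian eigenvalue of the path is $3$, with eigenvector $(1,-2,1)$. ∎

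### 2.4 A leaky flow

For the persistence time we need a second network. Put $R'(e)=1$ if $0\in e$ and $R'(e)=2$ otherwise. We write $\mathcal E^W_R$ and $\mathcal E^W_{R'}$ for the energies restricted to the edges inside a set $W$, and $\nu(u)=\sum_z\nu(z)u(z)$.

**Lemma 2.4.** *Let $d\ge2$, let $r$ be an integer of order $q^{-1/d}$, and let $W=[-r,r]^d\cap\mathbb Z^d$. There are real functions $\nu,\nu'$ on $W\setminus\{0\}$, each with sum $1$ and with $|\nu|,|\nu'|\le C_dr^{-d}$, such that, uniformly in $u\colon W\to\mathbb R$,*
$$
|\nu(u)-u(0)|\le\max_{z\sim0}|u(z)-u(0)|+\Big([1+o(1)]\,\frac{q^2}{\kappa}\,\mathcal E^W_R(u)\Big)^{1/2}, \tag{2.6}
$$
$$
|\nu'(u)-u(0)|^2\le[1+o(1)]\,\frac{q^2}{\kappa'}\,\mathcal E^W_{R'}(u). \tag{2.7}
$$

*Proof.* We first find a unit flow $\theta$ from $0$ to infinity with three properties:

- $\theta(0,z)=1/2d$ for $z\sim0$;
- $|\theta(z,z')|\le C_d(1+|z|)^{1-d}$;
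- $\sum_{e\subset W}R(e)\theta(e)^2\le[1+o(1)]q^2/\kappa$, respectively the same with $R'$ and $\kappa'$.

We use the standard expansions of the potential kernel and the Green function [10, Chapter 4], and basic facts on networks [11, Chapter 2].

For $d=2$, take $\theta(z,z')=\frac14[a(z')-a(z)]$, where $a(z)=\frac2\pi\log|z|+\mathrm{const}+O(|z|^{-2})$ is the potential kernel. Then $\sum_{e\subset W}\theta(e)^2=\frac1{2\pi}\log r+O(1)$. Both energies therefore equal $\frac1\pi\log r+O(1)=\frac1{2\pi}\log(1/q)+O(1)$.

For $d\ge3$ and $R'$, take $\theta(z,z')=[G(z)-G(z')]/2d$, where $G$ is the Green function. This is the unit current flow for $R'$. Its potential is $G(z)/d$ at $z\ne0$, and $(2G_d-1)/2d$ at $0$. So its energy, which is the effective resistance to infinity, equals $q^2/\kappa'$.

For $d\ge3$ and $R$, let $h$ be the equilibrium potential of $\{|z|_1\le1\}$, which has energy $K_d$. Take $\theta(z,z')=[h(z)-h(z')]/(K_dR(e))$ on edges $e=\{z,z'\}$ not containing $0$. By symmetry each neighbour of $0$ emits $1/2d$, so $\theta(0,z)=1/2d$ completes this to a unit flow, with energy $1/K_d$. The function $h$ tends to $0$ and is harmonic for simple random walk outside a finite set. It is therefore a finite linear combination of translates of $G$, which gives the required decay.

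We now let the flow leak. Fix a Lipschitz function $\chi\colon\mathbb R^d\to[0,1]$ that is $1$ on $[-\frac12,\frac12]^d$ and $0$ outside $[-\frac34,\frac34]^d$. Put
$$
\varphi(z,z')=\chi\Big(\frac{z+z'}{2r}\Big)\theta(z,z'),\qquad\nu(z)=1_{\{z=0\}}-\sum_{z'\sim z}\varphi(z,z').
$$
Then $\nu$ has sum $1$ and is supported in $\{r/3\le|z|_\infty\le r\}$. There $\theta$ is divergence-free, so $|\nu|\le C_dr^{-1}r^{1-d}$. Summation by parts gives
$$
\nu(u)-u(0)=\sum_{\{z,z'\}\subset W,\ z\sim z'}\varphi(z,z')\,[u(z')-u(z)].
$$
Apply Cauchy–Schwarz on the edges of positive resistance and use $|\varphi|\le|\theta|$. This gives (2.6), and the same construction for $R'$ gives $\nu'$ and (2.7). ∎

## 3 Proof of Theorem 1.2(a–b)

### 3.1 Upper bound

We apply Lemma 2.1 to a function $\Phi$ that counts clusters of particles, with two nearby clusters counted as less than two.

#### 3.1.1 The case $d=2$

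Put $r=q^{-1/2}/\log(1/q)$. Let $h(z)=1$ for $|z|\le10$, let $h(z)=\log(r/|z|)/\log(r/10)$ for $10\le|z|\le r$, and let $h(z)=0$ for $|z|\ge r$. Then
$$
\sum_e(\nabla_eh)^2=[1+o(1)]\,\frac{2\pi}{\log r}=[1+o(1)]\,\frac{2\kappa}{q^2},\qquad q^3r^2=o(\kappa). \tag{3.1}
$$
Define
$$
\zeta_x=\eta_x\Big(1-\frac12\sum_{y\sim x}\eta_y\Big),\qquad
\Phi=\frac32\sum_x\zeta_x-\frac12\sum_{x,y}h(x-y)\zeta_x\zeta_y, \tag{3.2}
$$
where the last sum includes $x=y$. We have $|\zeta_x|\le\eta_x$. For a configuration with at most three particles, $\sum_x\zeta_x$ is the number of clusters.

Let $Q=[-3,3]^2$. Let $N_1$ and $N_2$ be the numbers of particles in $Q\setminus\{0\}$ and in $\{|z|\le r+2\}\setminus Q$. They are independent. A flip at $0$ changes $\zeta_x$ only for $|x|\le1$. Hence $\nabla_0\Phi$ depends only on these $N_1+N_2$ particles, and $|\nabla_0\Phi|\le C(1+N_2)$. It equals $1$ when $N_1=N_2=0$, so
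$$
\mu(\nabla_0\Phi)=1+O(qr^2)=1+o(1).
$$
To estimate $\mu(c_0(\nabla_0\Phi)^2)$, we split $\{c_0=1\}$ into three events.

*(i) $N_1=1$.* The particle is at some $z\sim0$, and the flip changes $(\zeta_0,\zeta_z)$ from $(0,1)$ to $(\frac12,\frac12)$. Therefore
$$
\nabla_0\Phi=\frac12\sum_{y\notin Q}\zeta_y\,[h(y-z)-h(y)].
$$
For weights $b_y\ge0$ supported on $O(r^2)$ sites, $\mu((\sum_yb_y\eta_y)^2)\le q[1+O(qr^2)]\sum_yb_y^2$. Summing over the four choices of $z$ counts every edge twice. The contribution is thus at most
$$
[1+o(1)]\,\frac{q^2}{2}\sum_e(\nabla_eh)^2=[1+o(1)]\,\kappa.
$$

*(ii) $N_1=2$ and $N_2=0$.* We may evaluate $\nabla_0\Phi$ on $A\cap Q$, where all distances are less than $10$. There $\Phi=\frac32k-\frac12k^2$, with $k$ the number of clusters. Since $c_0=1$, we have $k\in\{1,2\}$ both with and without the origin. Both values give $\Phi=1$, so $\nabla_0\Phi=0$.

*(iii) $N_1\ge3$, or $N_1=2$ and $N_2\ge1$.* The contribution is $O(q^3+q^3r^2)=o(\kappa)$.

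Lemma 2.1 now gives $\mathrm{gap}\le[1+o(1)]\kappa$.

#### 3.1.2 The case $d\ge3$

Fix a function $h$ as in Definition 1.1(c), independent of $q$. By convexity we may take it even. Put
$$
U(\emptyset)=0,\qquad U(\{x\})=1,\qquad U(\{x,y\})=2-h(x-y).
$$
For mobile $T$, let $U(T)$ be the average of $U(T\setminus\{y\})$ over those $y\in T$ with $c_y(T)=1$.

Put $\alpha(S)=\sum_{S'\subset S}(-1)^{|S\setminus S'|}U(S')$ whenever $U(S)$ has been defined, and $\alpha(S)=0$ for all other finite $S$. Then $\alpha$ is translation invariant. It vanishes on sets of large diameter, since a distant pair gives $2-2$ and a mobile triple of large diameter gives $2-5+3$. So $\Phi(A)=\sum_{S\subset A}\alpha(S)$ has the form required in Lemma 2.1, and $\Phi=U$ wherever $U$ is defined.

The local function $\nabla_0\Phi$ does not depend on $q$. It equals $1$ on the empty configuration, and $0$ on $\{z\}$ for $z\sim0$. Hence $\mu(\nabla_0\Phi)=1+O(q)$ and
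$$
\mu\big(c_0(\nabla_0\Phi)^2\big)=q^2\sum_T\sum_{y\in T}c_y(T)\,[U(T)-U(T\setminus\{y\})]^2+O(q^3),
$$
where $T$ runs over mobile triples modulo translations.

The numbers $t_y=U(T)-U(T\setminus\{y\})$ give equality in (2.5), and $t_{x+z}-t_{x+z'}=h(z')-h(z)$. Representations modulo translations correspond one-to-one to edges not containing $0$. The double sum therefore equals $\mathcal E_R(h)$. Letting $q\downarrow0$ and then optimizing over $h$, we obtain $\mathrm{gap}\le[1+o(1)]K_dq^2$.

### 3.2 Lower bound

For a box $\Lambda$ and a function $f$ of $A\cap\Lambda$, put
$$
V_\Lambda(f)=\min_{c\in\mathbb R}\mu\big(1_{\{N_\Lambda\ge1\}}(f-c)^2\big).
$$
Let $\gamma(\Lambda)$ be the largest constant such that $\gamma(\Lambda)V_\Lambda(f)\le\mathcal D_\Lambda(f)$ for all such $f$. This is the gap of the process on the non-empty subsets of $\Lambda$.

Fix a large $M$ and put $L=\lceil(M/q)^{1/d}\rceil$. Let $\mathcal B_L$ be the family of boxes with all sides in $[L,3L]$. The next two lemmas are proved in Appendices A and B.

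**Lemma 3.1.** *If $M$ is large enough, then for all small enough $q$,*
$$
\mathrm{gap}\ge e^{-C_d/\sqrt M}\min_{\Lambda\in\mathcal B_L}\gamma(\Lambda).
$$

**Lemma 3.2.** *Let $m\ge16$ and $\pi(n)=e^{-m}m^n/n!$. If $\sum_{n\ge1}\pi(n)F(n)=0$ and $\sum_{n\ge1}\pi(n)F(n)^2=1$, then*
$$
\sum_{n\ge1}n\pi(n)\,[F(n+1)-F(n)]^2\ge1-\frac4{\sqrt m}.
$$

The lower bound $\mathrm{gap}\ge[1+o(1)]\kappa$ follows from Lemma 3.1 and the next proposition, by letting $q\downarrow0$ and then $M\to\infty$.

**Proposition 3.3.** *For $d\ge2$ and fixed $M\ge16$,*
$$
\liminf_{q\downarrow0}\ \min_{\Lambda\in\mathcal B_L}\frac{\gamma(\Lambda)}{\kappa}\ge1-\frac4{\sqrt M}.
$$

*Proof.* There are five steps.

**1. Projection on the number of particles.** Call the left-hand side $\gamma_*$. We may assume that $\gamma_*<1$. Take a sequence $q\downarrow0$ and boxes $\Lambda\in\mathcal B_L$ along which $\gamma(\Lambda)/\kappa\to\gamma_*$ and $q|\Lambda|\to m\in[M,3^dM]$. Choose optimal functions $f$, normalized so that
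$$
f(\emptyset)=0,\qquad\mu(f)=0,\qquad\mu(f^2)=1,\qquad\mathcal D_\Lambda(f)=\gamma(\Lambda)\le\kappa.
$$
Let $\mu_n$ be the uniform measure on the $n$-point subsets of $\Lambda$. Put $F(n)=\mu_n(f)$ and $\pi_\Lambda(n)=\mu(N_\Lambda=n)$, so that $\pi_\Lambda(n)\to\pi(n)$. By (2.3–2.4),
$$
\sum_n\pi_\Lambda(n)\,\mathrm{Var}_{\mu_n}(f)\to0,\qquad\text{hence}\qquad\sum_{n\ge1}\pi_\Lambda(n)F(n)^2\to1. \tag{3.3}
$$
Along a subsequence, $F$ converges pointwise to some $F_*$.

Decompose $\mathcal D_\Lambda(f)=\sum_{n\ge1}D_n$, where
$$
D_n=q^{n+1}p^{|\Lambda|-n}\sum_{A\subset\Lambda,\ |A|=n+1}\ \sum_{y\in A}c_y(A)\,(\nabla_yf(A))^2 \tag{3.4}
$$
collects the transitions between $n$ and $n+1$ particles.

**2. Tightness.** This step uses a resistance argument from [7]. With unit resistances, the effective resistance between two sites of $\Lambda$ is at most $C\log L$ for $d=2$ and at most $C$ for $d\ge3$. In both cases it is at most $Cq^2/\kappa$. For $A\ne\emptyset$, the function $y\mapsto f(A\cup\{y\})$ equals $f(A)$ on $A$. Hence, for every $y\in\Lambda$,
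$$
[f(A\cup\{y\})-f(A)]^2\le\frac{Cq^2}{\kappa}\sum_{\{z,z'\}\subset\Lambda,\ z\sim z'}[f(A\cup\{z\})-f(A\cup\{z'\})]^2.
$$
Multiply by $q$, integrate over $A\ne\emptyset$, and sum over $y$. On the right, a term with $z,z'\notin A$ is an exchange, which is controlled by (2.2). A term with exactly one of $z,z'$ in $A$ is an allowed flip. The right-hand side is therefore at most
$$
C|\Lambda|\,\frac{q^2}{\kappa}\Big(\frac{8d}q+2d\Big)\mathcal D_\Lambda(f)\le C.
$$
On the left, use Jensen's inequality and the identity $q(|\Lambda|-n)\pi_\Lambda(n)=p(n+1)\pi_\Lambda(n+1)$. This gives
$$
\sum_{n\ge1}(n+1)\pi_\Lambda(n+1)\,[F(n+1)-F(n)]^2\le C.
$$
The same identity, with $F(n+1)^2\le2[F(n+1)-F(n)]^2+2F(n)^2$, yields $\sum_nn\pi_\Lambda(n)F(n)^2\le C$. We may thus pass to the limit:
$$
\sum_{n\ge1}\pi(n)F_*(n)=0,\qquad\sum_{n\ge1}\pi(n)F_*(n)^2=1. \tag{3.5}
$$

**3. A pair in an empty window.** Fix $n\ge1$ and a small $\varepsilon>0$. Put $r=\lfloor\varepsilon L\rfloor$, and take $W$ and $\nu$ from Lemma 2.4. Let $\mathcal P$ be the set of pairs $(x,B)$ with
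$$
x+W\subset\Lambda,\qquad B\subset\Lambda\setminus(x+[-3r,3r]^d),\qquad|B|=n-1.
$$
There are at least $(1-2\varepsilon)^d|\Lambda|$ choices of $x$, and each excludes at most $(7\varepsilon)^d|\Lambda|$ sites from $B$. Since $(q|\Lambda|)^np^{|\Lambda|}/(n-1)!\to n\pi(n)$, for small $q$ we have
$$
|\mathcal P|\,q^np^{|\Lambda|}\ge(1-C_{n,d}\,\varepsilon)\,n\pi(n), \tag{3.6}
$$
where $C_{n,d}$ depends only on $n$ and $d$. We take $\varepsilon<1/(2C_{n,d})$. Define
$$
u(z)=\frac1{|\mathcal P|}\sum_{(x,B)\in\mathcal P}f(\{x,x+z\}\cup B),\qquad z\in W.
$$

An $n$-point set can be written as $\{x\}\cup B$ in at most $n$ ways. So $u(0)=\mu_n(\psi_0f)$, where $\mu_n(\psi_0)=1$ and
$$
0\le\psi_0\le n\binom{|\Lambda|}n\Big/|\mathcal P|\le C.
$$
Similarly, $\nu(u)=\mu_{n+1}(\psi_1f)$, where $\mu_{n+1}(\psi_1)=1$ and
$$
|\psi_1|\le n(n+1)\,C_dr^{-d}\binom{|\Lambda|}{n+1}\Big/|\mathcal P|\le C.
$$
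By (3.3) and Cauchy–Schwarz,
$$
u(0)\to F_*(n),\qquad\nu(u)\to F_*(n+1). \tag{3.7}
$$

**4. Reduction to one random walk.** Let $(x,B)\in\mathcal P$ and let $\{z,z'\}$ be an edge in $W\setminus\{0\}$. Put $T=\{x,x+z,x+z'\}$ and $t_y=\nabla_yf(T\cup B)$. Then
$$
f(\{x,x+z\}\cup B)-f(\{x,x+z'\}\cup B)=t_{x+z}-t_{x+z'}.
$$
Apply Jensen's inequality to $u$, group the terms according to $(T,B)$, and use Lemma 2.3. This gives
$$
|\mathcal P|\,\mathcal E^W_R(u)\le\sum_{(T,B)}\sum_{y\in T}c_y(T)\,(\nabla_yf(T\cup B))^2,
$$
where the sum runs over the distinct pairs $(T,B)$ that occur.

For $y\in T$ we have $T=(T\cup B)\cap(y+[-2r,2r]^d)$. Thus $(T\cup B,y)$ determines $(T,B)$, and no transition is counted twice. By (3.4),
$$
q^2\,\mathcal E^W_R(u)\le\frac{D_{n+1}}{|\mathcal P|\,q^np^{|\Lambda|}}. \tag{3.8}
$$
For fixed $z\sim0$, the difference $u(z)-u(0)$ is an average over distinct allowed flips between $n$ and $n+1$ particles. Hence
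$$
[u(z)-u(0)]^2\le\frac{D_n}{|\mathcal P|\,q^{n+1}p^{|\Lambda|}}\le\frac{C\kappa}q\to0. \tag{3.9}
$$

**5. Conclusion.** Insert (3.6–3.9) into (2.6) and let $\varepsilon\downarrow0$. For every $n\ge1$ we obtain
$$
\liminf\frac{D_{n+1}}\kappa\ge n\pi(n)\,[F_*(n+1)-F_*(n)]^2.
$$
Sum over $n$. By Fatou's lemma, (3.5) and Lemma 3.2, we get $\gamma_*\ge1-4/\sqrt m\ge1-4/\sqrt M$. ∎

## 4 Proof of Theorem 1.2(c)

### 4.1 Upper bound

The test function describes a long empty interval. Take a smooth $\chi\not\equiv0$ supported in $[1,2]$, and put $H(y)=p^{-y/2}\chi(y/\ell)$ with $\ell\ge3$. Let $X$ be the leftmost particle in $\{1,2,\dots\}$, and put $g=H(X+\frac12\eta_{X+1})$, with $g=0$ if there is no such particle. Let $g^*$ be the image of $g$ under the reflection $x\mapsto1-x$, and put $f=gg^*$.

The function $f$ is local. It vanishes before and after any allowed flip at $0$ or $1$. Hence
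$$
\frac{\mathcal D(f)}{\mu(f^2)}=\frac{2\,\mathcal D_+(g)}{\mu(g^2)},
$$
where $\mathcal D_+$ contains the flips at sites $x\ge2$. The only allowed creations at these sites that change $g$ are those at $X\pm1$. By the second expression in (1.1),
$$
\mu(g^2)=\sum_{x\ge1}qp^{x-1}\big[pH(x)^2+qH(x+\tfrac12)^2\big],
$$
$$
\mathcal D_+(g)=q\sum_{x\ge1}qp^{x-1}\Big\{p\big[H(x-\tfrac12)-H(x)\big]^2+p\big[H(x+\tfrac12)-H(x)\big]^2+q\big[H(x-\tfrac12)-H(x+\tfrac12)\big]^2\Big\}.
$$
Let $\ell\to\infty$ at fixed $q$. Then $\mu(f)^2/\mu(f^2)\le\mu(f\ne0)\to0$, and we obtain
$$
\mathrm{gap}\le2q\,\frac{p(p^{1/4}-1)^2+p(p^{-1/4}-1)^2+q(p^{1/4}-p^{-1/4})^2}{p+qp^{-1/2}}=[1+O(q)]\,\frac{q^3}4.
$$

### 4.2 Lower bound

We bound the variance by revealing the configuration from the left, and again from the right. The two bounds involve orthogonal parts of the same gradient, which gains a factor $2$.

Fix a local function $f$ and put $\Delta^2=\mathcal D(f)/(pq^2)$. For a family $Y=(Y_x)_{x\in\mathbb Z}$ of random variables, write
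$$
\|Y\|^2=\sum_x\mu(Y_x^2),\qquad[Y]^2=\sum_x\mathrm{Var}(Y_x).
$$
All families below have finitely many non-zero terms.

**1. Gradients along an edge.** Let $f_x^{ij}$ be $f$ with $(\eta_x,\eta_{x+1})$ set to $(i,j)$. Put
$$
b_x=f_x^{11}-f_x^{01},\qquad b'_x=f_x^{11}-f_x^{10},\qquad v_x=b_x-b'_x,\qquad\hat v_x=(1-\eta_{x-1})(1-\eta_{x+2})v_x.
$$
Since $q\mu(b_x^2)=\mu(\eta_{x+1}(\nabla_xf)^2)$, we have $\|b\|\le\Delta$. Likewise $\|b'\|\le\Delta$, so $\|v\|\le2\Delta$. From $\hat v_x^2\le2(1-\eta_{x-1})b_x^2+2(1-\eta_{x+2})(b'_x)^2$ we get the sharper bound
$$
\|\hat v\|^2\le\frac2q\sum_x\mu\Big(\big\{(1-\eta_{x-1})\eta_{x+1}+\eta_{x-1}(1-\eta_{x+1})\big\}(\nabla_xf)^2\Big)\le2\Delta^2.
$$

Let $E_x$ denote conditional expectation given $(\eta_y)_{y<x}$, and $E_x^+$ conditional expectation given $(\eta_y)_{y>x+1}$. Put
$$
a_-^2=\sum_x\mathrm{Var}(E_x\hat v_x),\qquad a_+^2=\sum_x\mathrm{Var}(E_x^+\hat v_x).
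$$
The two $\sigma$-fields are independent, so the centred conditional expectations are projections on orthogonal subspaces. Hence $a_-^2+a_+^2\le\|\hat v\|^2\le2\Delta^2$. After reflecting $f$ if necessary, we may assume that
$$
a_-\le\Delta. \tag{4.1}
$$

**2. A recursion for the martingale increments.** Put $m_x=E_x\nabla_xf$. Then $E_{x+1}f-E_xf=(\eta_x-q)m_x$, so
$$
\mathrm{Var}(f)=pq\,\|m\|^2. \tag{4.2}
$$
Define
$$
k_x=p\,E_x(f_x^{01}-f_x^{00}),\qquad\tilde m_x=(1-\eta_{x-1})m_x,\qquad\tilde k_x=(1-\eta_{x-1})k_x.
$$
Splitting according to $\eta_{x+1}$, respectively $\eta_x$, gives
$$
m_x=k_x+pE_xv_x+qE_xb_x,\qquad\tilde m_{x+1}=\frac{1-\eta_x}p\,k_x. \tag{4.3}
$$
A flip at $x$ is allowed when $\eta_{x-1}=1$, which gives the first bound below. The second follows from it and the first identity in (4.3):
$$
\|m-\tilde m\|\le\sqrt q\,\Delta,\qquad\|k-\tilde k\|\le\|m-\tilde m\|+\|v\|+q\|b\|\le4\Delta. \tag{4.4}
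$$
The same identity gives
$$
\tilde m_x-\tilde k_x=pE_x\hat v_x+(1-\eta_{x-1})\big\{pE_x(\eta_{x+2}v_x)+qE_xb_x\big\}.
$$
By Cauchy–Schwarz, $|E_x(\eta_{x+2}v_x)|^2\le qE_x(v_x^2)$. With (4.1) this yields
$$
[\tilde m-\tilde k]\le(1+3\sqrt q)\,\Delta. \tag{4.5}
$$

**3. Closing the recursion.** By the second identity in (4.3), $\mu(\tilde m_{x+1})=\mu(k_x)$ and $p\,\mu(\tilde m_{x+1}^2)=\mu(k_x^2)$. Therefore
$$
q\,\|\tilde m\|^2=[\tilde m]^2-[k]^2,\qquad\|\tilde k\|\le\|k\|\le\|\tilde m\|. \tag{4.6}
$$
The variables $\tilde k_x$ and $k_x-\tilde k_x$ have disjoint supports, so their covariance is minus the product of their means. The second is supported on an event of probability $q$. With (4.4) we get
$$
[k]^2\ge[\tilde k]^2-2\sqrt q\,\|\tilde k\|\,\|k-\tilde k\|\ge[\tilde k]^2-8\sqrt q\,\Delta\,\|\tilde m\|.
$$
Since $[\,\cdot\,]$ is a Hilbert seminorm, $[\tilde m]^2-[\tilde k]^2\le2[\tilde m]\,[\tilde m-\tilde k]$. Inserting these two bounds and (4.5) into (4.6), we find
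$$
q\,\|\tilde m\|\le(2+14\sqrt q)\,\Delta.
$$
By (4.2) and (4.4), it follows that
$$
\mathrm{Var}(f)\le\frac pq\,(2+15\sqrt q)^2\Delta^2=\frac{(2+15\sqrt q)^2}{q^3}\,\mathcal D(f).
$$
This completes the proof of Theorem 1.2. ∎

## 5 Proof of Theorem 1.3

We estimate the right-hand side of (2.1) from both sides.

### 5.1 Upper bound

**Lemma 5.1.** *Uniformly in $g\in\mathcal V_0$, $\ \mu(g)^2\le[1+o(1)]\,\mathcal D(g)/\kappa'$.*

*Proof.* Fix $\varepsilon>0$ and $M>\omega:=(2\varepsilon)^d$. Put $r=\lfloor\varepsilon q^{-1/d}\rfloor$ and take $W$ and $\nu'$ from Lemma 2.4. Let $\Lambda\supset W$ be a cube with $q|\Lambda|\to M$. Define
$$
u(z)=\mu\big(g\mid A\cap W=\{z\}\big),\qquad z\in W,
$$
so that $u(0)=0$.

For neighbours $z,z'\in W$, put $J(z,z')=\mu((\nabla_{z'}g)^2\mid A\cap W=\{z\})$. Comparing with the configuration in which both sites are occupied gives
$$
\tfrac12[u(z)-u(z')]^2\le J(z,z')+J(z',z).
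$$
For $z\sim0$ we have $u(z)^2\le J(z,0)$. By (1.1), $q^2p^{|W|-1}\sum J(z,z')\le\mathcal D(g)$, where the sum runs over ordered pairs of neighbours. Hence $q^2p^{|W|}\mathcal E^W_{R'}(u)\le\mathcal D(g)$, and (2.7) gives
$$
\nu'(u)^2\le[e^{\omega}+o(1)]\,\mathcal D(g)/\kappa'. \tag{5.1}
$$

It remains to compare $\nu'(u)$ with $\mu(g)$. We have $\nu'(u)=\mu(\psi g)$, where $\psi=\nu'(z)/(qp^{|W|-1})$ on $\{A\cap W=\{z\}\}$, $z\ne0$, and $\psi=0$ otherwise. This function has mean $1$ and is bounded uniformly in $q$. With $\bar\psi=\mu(\psi\mid N_\Lambda)$,
$$
\nu'(u)-\mu(g)=\mu\big((\psi-\bar\psi)g\big)+\mathrm{Cov}(\bar\psi,g). \tag{5.2}
$$
The ratio $\kappa/\kappa'$ depends only on $d$. By (2.3–2.4), the first term in (5.2) is $o(1)\,(\mathcal D(g)/\kappa')^{1/2}$. By Theorem 1.2, the second is at most $(C_d\mathrm{Var}(\bar\psi)\,\mathcal D(g)/\kappa')^{1/2}$ in absolute value.

On $\{N_\Lambda=n\}$,
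$$
\bar\psi=\frac1{qp^{|W|-1}}\binom{|\Lambda|-|W|}{n-1}\Big/\binom{|\Lambda|}n\ \longrightarrow\ e^\omega\,\frac nM\Big(1-\frac\omega M\Big)^{n-1}.
$$
If $n$ is Poisson with mean $M$, then the last expression stays bounded and tends to $1$ in probability as $M\to\infty$. Hence $\lim_{M\to\infty}\lim_{q\downarrow0}\mathrm{Var}(\bar\psi)=0$. Combine (5.1–5.2) and let $q\downarrow0$, $M\to\infty$ and $\varepsilon\downarrow0$, in this order. ∎

### 5.2 Lower bound

**Lemma 5.2.** *For every $\delta>0$ there are $g=g_q\in\mathcal V_0$ with $\mu((g-1)^2)\to0$ and $\mathcal D(g)\le[1+\delta+o(1)]\,\kappa'$.*

*Proof.* For $d=2$, take $h$ from Section 3.1.1. By (3.1), $q^2\mathcal E_{R'}(h)=[1+o(1)]\kappa'$. For $d\ge3$, the effective resistance for $R'$ was computed in the proof of Lemma 2.4. By the Dirichlet principle, there is a fixed finitely supported $h$ with $h(0)=1$ and $q^2\mathcal E_{R'}(h)\le(1+\delta)\kappa'$.

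Let $S$ be the set of sites within distance $1$ of the support of $h$. In both cases $q|S|\to0$ and $q^3|S|=o(\kappa')$. With $\zeta_x$ given by the formula in (3.2), put
$$
g=(1-\eta_0)\Big(1-\sum_xh(x)\zeta_x\Big).
$$
Then $|g-1|\le C|A\cap S|$, so $\mu((g-1)^2)=O(q|S|)$.

For $y\ne0$, the gradient $\nabla_yg$ is bounded, and it vanishes unless $y\in S$ and $\eta_0=0$. If $y$ has exactly one occupied neighbour $y'$, then $|\nabla_yg|\le\frac12|h(y)-h(y')|$. Two or more occupied neighbours have probability $O(q^2)$.

For $y=0$, we have $|\nabla_0g|=|1-h(z)|$ when some $z\sim0$ is the only particle in $S\setminus\{0\}$. The other configurations contribute $O(q^2|S|)$ to $\mu(c_0(\nabla_0g)^2)$. Altogether,
$$
\mathcal D(g)\le q^2\mathcal E_{R'}(h)+O(q^3|S|).\qquad∎
$$

Insert Lemmas 5.1–5.2 into (2.1), using $\mu(g^2)\ge\mu(g)^2$ for the upper bound. For every $s\ge0$ we obtain
$$
\int_0^\infty e^{-st}\,\mathbb P_\mu(\kappa'\tau>t)\,dt\to\frac1{1+s}.
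$$
The case $s=0$ gives the mean. The case $s>0$ gives convergence of the Laplace transform of $\kappa'\tau$ to that of the exponential law. This proves Theorem 1.3. ∎

## A Appendix: bisection with a small loss

Here we prove Lemma 3.1, following the bisection scheme of [3].

**Lemma A.1.** *Let $\Lambda_1$, $\Lambda_2$ and $\Lambda=\Lambda_1\cup\Lambda_2$ be boxes, and suppose that $\epsilon=p^{|\Lambda_1\cap\Lambda_2|/2}\le\frac12$. Then, for every function $f$ of $A\cap\Lambda$,*
$$
V_\Lambda(f)\le(1+17\epsilon)\Big[\frac{\mathcal D_{\Lambda_1}(f)}{\gamma(\Lambda_1)}+\frac{\mathcal D_{\Lambda_2}(f)}{\gamma(\Lambda_2)}\Big].
$$

*Proof.* Put $\Omega_j=\{N_{\Lambda_j}\ge1\}$ and $\Omega=\{N_{\Lambda_1\cap\Lambda_2}\ge1\}$. Let $g_j$ be the mean of $f$ given $\Omega_j$ and $A\setminus\Lambda_j$, viewed as a function of $A\cap(\Lambda\setminus\Lambda_j)$. By the definition of $\gamma$,
$$
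\sigma_j:=\mu\big(1_{\Omega_j}(f-g_j)^2\big)\le\mathcal D_{\Lambda_j}(f)/\gamma(\Lambda_j).
$$
Put $\sigma=\sigma_1+\sigma_2$ and $c=\mu(f\mid\Omega)$.

Given $\Omega$, the configurations in $\Lambda_1$ and $\Lambda\setminus\Lambda_1$ are independent. The function $g_1$ depends only on the second, and $g_2$ only on the first. Tensorization of the variance gives
$$
\mu\big(1_\Omega(f-c)^2\big)\le\sum_{j=1,2}\mu\big(1_\Omega(f-g_j)^2\big)\le\sigma. \tag{A.1}
$$
Since $g_j$ is independent of $\Omega$, it follows that $\mu((g_j-c)^2)\le4\sigma/\mu(\Omega)\le16\sigma/3$. As $\mu(\Omega^c)=\epsilon^2$,
$$
\mu\big(1_{\Omega_j\setminus\Omega}(f-c)^2\big)\le(1+\epsilon)\,\mu\big(1_{\Omega_j\setminus\Omega}(f-g_j)^2\big)+(1+\epsilon^{-1})\,\epsilon^2\,\frac{16\sigma}3.
$$
The last term is at most $8\epsilon\sigma$. Adding these bounds for $j=1,2$ to the first inequality in (A.1) gives $V_\Lambda(f)\le(1+17\epsilon)\sigma$. ∎

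*Proof of Lemma 3.1.* Let $\Lambda$ have all sides at least $L$, and one side $\{1,\dots,\ell\}$ with $\ell>3L$. Put $\xi=(M\ell/L)^{1/2}$ and $s=\lceil\xi\rceil$. We have $\ell/s\ge L/(2\sqrt M)$, which is large for small $q$. So there are integers
$$
\ell/3\le t_0<\dots<t_s\le2\ell/3,\qquad t_i-t_{i-1}\ge\ell/(4s).
$$
For $1\le i\le s$, let $\Lambda_1^i$ and $\Lambda_2^i$ be the parts of $\Lambda$ where this coordinate is $\le t_i$, respectively $>t_{i-1}$. Their lengths in this direction lie in $[L,2\ell/3]$.

The overlaps $\Lambda_1^i\cap\Lambda_2^i$ are disjoint, so
$$
\frac1s\sum_{i=1}^s\big[\mathcal D_{\Lambda_1^i}(f)+\mathcal D_{\Lambda_2^i}(f)\big]\le\Big(1+\frac1s\Big)\mathcal D_\Lambda(f).
$$
Moreover, $q|\Lambda_1^i\cap\Lambda_2^i|\ge\xi^2/(4s)\ge\xi/8$, so $\epsilon\le e^{-\xi/16}\le\frac12$ for large $M$. Averaging Lemma A.1 over $i$ gives
$$
\gamma(\Lambda)\ge e^{-C_d/\xi}\min_{i,j}\gamma(\Lambda_j^i).
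$$

Iterate until all boxes belong to $\mathcal B_L$. Along any sequence of cuts, the successive lengths in a given direction shrink by a factor $2/3$ or less, and they exceed $3L$ whenever they are cut. The sum of $1/\xi$ along the sequence is therefore at most $C_d/\sqrt M$. This proves the claimed lower bound for $\gamma(\Lambda)$, uniformly in $\Lambda$. Finally, for local $f$ we have $\mathcal D_\Lambda(f)\le\mathcal D(f)$, and $V_\Lambda(f)\to\mathrm{Var}(f)$ as $\Lambda\uparrow\mathbb Z^d$. ∎

## B Appendix: the gap of the limiting birth-death chain

*Proof of Lemma 3.2.* We use the weighted-increment method of Chen [5]. Consider the chain on $\{1,\dots,K\}$ with birth rate $n$ for $n<K$ and death rate $a_n=n(n-1)/m$. It is reversible with respect to $\pi$, with conductances $n\pi(n)$. It suffices to show that its gap $\lambda_K$ is at least $1-4/\sqrt m$, and then let $K\to\infty$ in its Poincaré inequality.

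Let $g_1,\dots,g_{K-1}$ be the increments of an eigenfunction for $\lambda_K$, and put $g_0=g_K=0$. Then
$$
\lambda_Kg_n=(n+a_{n+1})g_n-(n+1)g_{n+1}-a_ng_{n-1},\qquad1\le n<K.
$$
Put $\lambda=1-2/\sqrt m$. Define positive weights by $w_1=1$ and $w_{n+1}/w_n=(n-\lambda)/(n+1)$. Scale the eigenfunction so that $|g_j|\le w_j$ for all $j\ge1$ and $g_n=w_n$ for some $n$.

If $n=1$, then $a_1=0$ gives $\lambda_K\ge\lambda+a_2\ge\lambda$. If $n\ge2$, then
$$
\lambda_K\ge\lambda+a_{n+1}-a_n\frac{w_{n-1}}{w_n}
=\lambda+\frac nm\cdot\frac{(1-\lambda)n-(1+\lambda)}{n-1-\lambda}
\ge\lambda-\frac{4}{m(1-\lambda)}=1-\frac4{\sqrt m}.
$$
The last inequality uses $(1-\lambda)n-(1+\lambda)\ge-2$ and $n/(n-1-\lambda)\le2/(1-\lambda)$. ∎
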